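\documentclass[12pt]{article}

\usepackage{amsmath, amsthm, amssymb, bm}

\numberwithin{equation}{section}

\DeclareMathOperator{\pf}{Pf}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\sech}{sech}

\def\ii{\mathtt{i}}
\def\inlaw{\stackrel{\mathtt{d}}{=}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{\textbf{Convexity of persistence exponents, a conditioned Gaussian power series and Pfaffians}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the persistence exponent of a stationary Gaussian process is a convex function of the logarithm of its spectral density. We find its tangent exactly at the real Gaussian power series, by showing that this series, conditioned to stay positive, has Pfaffian product moments. As consequences we obtain an explicit lower bound for general persistence exponents and the derivative at $d=2$ of the exponent of the $d$-dimensional heat equation. We also prove the strict monotonicity conjectured by Feldheim, Feldheim and Mukherjee.
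\end{abstract}

\section{Introduction}

The probability that a stationary Gaussian process has no zero in a long interval has been studied since the work of Rice \cite{Rice} and Slepian \cite{Sl}. Its exponential rate of decay is called the persistence exponent; see the surveys \cite{AS,BMS}. Feldheim, Feldheim and Mukherjee \cite{FFM} proved that the exponent exists under mild assumptions, that it is continuous in the spectral measure, and that it does not decrease when spectral mass is added away from the origin. Its value is known in very few cases. The best known open case is the exponent $\vartheta(d)$ of the heat equation in $\R^d$ with white noise initial data \cite{DHZ,MSBC}. The same exponents govern the probability that a random polynomial has no real zero \cite{DPSZ,DM,GM}.

One process of this family is exactly solvable. Consider the power series
\begin{equation}\label{eq:f}
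f(z)=\sum_{k=0}^\infty a_kz^k
\end{equation}
with independent real standard Gaussian coefficients. Matsumoto and Shirai \cite{MS} and Forrester \cite{F} showed that its real zeros form a Pfaffian point process, in analogy with the theorem of Peres and Vir\'ag \cite{PV} for complex coefficients. After a change of time and normalization, $f$ is the process attached to the heat equation with $d=2$. Poplavskyi and Schehr \cite{PS} derived the value $\vartheta(2)=3/16$ and related it to the Ising exponent of \cite{DHP}. FitzGerald, Tribe and Zaboronski \cite{FTZ} proved it together with the constant term, and Dornic and Conte \cite{DC} expressed the probability for a finite interval by a Painlev\'e transcendent. All these results concern one covariance. Formal expansions of the exponent are available around Markov processes \cite{OCB} and around $d=0$ \cite{H}, but we know of no exact expansion around a smooth process.

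Here we show that the solvability of $f$ gives information on general stationary Gaussian processes. There are two steps. First, the persistence exponent is a \emph{convex} function of the logarithm of the spectral density, and it has a derivative, which is read off from the process conditioned to persist. Second, for $f$ the conditioned process can be found exactly: its product moments are Pfaffians divided by products of hyperbolic tangents. Together these give an explicit supporting hyperplane for the exponent. In particular,
\[
\vartheta(d)=\frac3{16}+\frac{6G-1}{8\pi^2}\,(d-2)+o(d-2),
\]
where $G$ is Catalan's constant. The argument also yields a new proof of the value $3/16$ which uses no Fredholm Pfaffian. The value of $\vartheta(d)$ for $d\ne2$ remains unknown.

The convexity comes from the variance inequality by which Cordero-Erausquelin, Fradelizi and Maurey \cite{CFM} proved the (B) conjecture for symmetric convex sets. The set of positive functions is not symmetric, but on a circle it is invariant under rotations, and this suffices. For the use of general symmetry groups in variance estimates see \cite{BC}. The moment formula comes from Gaussian integration by parts. As in \cite{BMR}, the boundary term is carried by functions with a degenerate zero. The conditioning identity \cite[Lemma 4.2]{MS} turns this term into a moment of the same order, so that we obtain a closed linear equation.

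The results are stated in Section~2. Section~3 collects the Gaussian inequalities and the facts from \cite{FFM} that we need. In Section~4 we replace the line by a circle. Sections 5 to 8 contain the proofs.

\section{Results}

\subsection{Notation}

We write $\ii=\sqrt{-1}$ and $\hat h(\omega)=\int e^{-\ii\omega t}h(t)\,dt$. Let $\cS$ be the set of continuous, even, strictly positive functions $S$ on $\R$ such that $S(\omega)=O(|\omega|^{-1-\delta})$ for some $\delta>0$. For $S\in\cS$ let $X_S$ be the centered stationary Gaussian process with covariance $\frac1{2\pi}\int e^{\ii\omega t}S(\omega)\,d\omega$. Its persistence exponent above the level $\ell\in\R$ is
\[
\theta^\ell(S)=-\lim_{T\to\infty}\frac1T\log P(X_S>\ell\text{ on }[0,T]).
\]
The limit exists and is finite \cite{FFM}. We put $\theta=\theta^0$. Rescaling of space and time gives
\begin{equation}\label{eq:scaling}
\theta(aS)=\theta(S),\qquad \theta(S(\cdot/a))=a\,\theta(S)\qquad(a>0).
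\end{equation}

Three functions appear throughout:
\[
c(t)=\sech\frac t2,\qquad \mu(t)=\tanh\frac t2,\qquad L(t)=\coth t-\frac{t}{\sinh^2t}.
\]
The function $L$ is the derivative of $t\coth t$. It is odd and real analytic, and $L(+\infty)=1$. The process
\[
X_*(t)=c(t)f(\mu(t)),\qquad t\in\R,
\]
is stationary, with covariance $c$ and spectral density $S_*(\omega)=2\pi\sech\pi\omega$.

For even $n$ let $\mathbb L(t_1,\dots,t_n)$ be the skew symmetric matrix $(L(t_j-t_i))_{i,j=1}^n$. For odd $n$ let it be the matrix of size $n+1$ obtained by adjoining $t_{n+1}=+\infty$, so that the last column has entries $1$ above the diagonal.

\subsection{The power series conditioned to stay positive}

We begin with $f$ conditioned to be positive on an interval $[-r,r]$ which exhausts $(-1,1)$.

\begin{theorem}\label{thm:moments}
As $T\to\infty$, the process $X_*$ conditioned to be positive on $[-T,T]$ converges in law, for the topology of locally uniform convergence, to a stationary process $X^+$. All product moments converge. The law of $X^+$ is determined by
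\begin{equation}\label{eq:moments}
E[X^+(t_1)\cdots X^+(t_n)]=\Big(\frac2{\sqrt\pi}\Big)^n
\frac{\pf\mathbb L(t_1,\dots,t_n)}{\prod_{1\le i<j\le n}\mu(t_j-t_i)}
\end{equation}
for distinct $t_1,\dots,t_n$.
\end{theorem}

For instance,
\[
E[X^+(0)]=\frac2{\sqrt\pi},\qquad E[X^+(0)X^+(t)]=\frac4\pi\frac{L(t)}{\mu(t)},\qquad \var X^+(0)=\frac4{3\pi}.
\]

\subsection{Convexity and the first variation}

The next two theorems hold on the whole class $\cS$ and at every level.

\begin{theorem}\label{thm:convex}
Let $\ell\in\R$, and let $S_0,S_1\in\cS$ satisfy $S_0(0)=S_1(0)$. Then
\[
\theta^\ell(S_0^{1-\lambda}S_1^\lambda)\le(1-\lambda)\,\theta^\ell(S_0)+\lambda\,\theta^\ell(S_1)\qquad(0\le\lambda\le1).
\]
\end{theorem}

By \eqref{eq:scaling}, the condition at the origin can be dropped when $\ell=0$.

\begin{theorem}\label{thm:variation}
For $S\in\cS$ and $\ell\in\R$ there is a unique even measure $\nu=\nu^\ell_S$ on $\R$, with a density bounded by $1/(4\pi)$, such that the following holds. If $g(0)=0$ and $Se^g\in\cS$, then the positive part of $g$ is $\nu$-integrable,
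\begin{equation}\label{eq:tangent}
\theta^\ell(S)+\int g\,d\nu\ \le\ \theta^\ell(Se^g),
\end{equation}
and
\begin{equation}\label{eq:derivative}
\lim_{\eps\downarrow0}\frac{\theta^\ell(Se^{\eps g})-\theta^\ell(S)}{\eps}=\int g\,d\nu.
\end{equation}
If in addition $g\in L^2(\R)$, the two sides of \eqref{eq:tangent} differ by at most $\frac1{8\pi}\int g^2\,d\omega$. Every nonempty open interval has positive $\nu$-measure.
\end{theorem}

\subsection{The tangent at the Gaussian power series}

Theorem \ref{thm:moments} allows us to compute the measure $\nu$ for $S_*$.

\begin{theorem}\label{thm:explicit}
The measure $\nu^0_{S_*}$ is
\[
\nu_*(d\omega)=\frac1{2\pi}\Big(\frac{\omega^2\cosh\pi\omega}{\sinh^2\pi\omega}+\frac1{4\cosh^2(\pi\omega/2)}\Big)d\omega,
\]
and $\theta(S_*)=\int\pi\omega\tanh(\pi\omega)\,\nu_*(d\omega)=\frac3{16}$. Consequently, for every $S\in\cS$ and $a>0$,
\begin{equation}\label{eq:universal}
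\theta(S)\ge a\Big(\frac3{16}+\int\log\frac{S(a\omega)\cosh\pi\omega}{S(0)}\,\nu_*(d\omega)\Big).
\end{equation}
\end{theorem}

By \eqref{eq:derivative}, the bound \eqref{eq:universal} with $a=1$ is exact to first order at $S_*$.

The solution of the heat equation in $\R^d$, observed at one point in logarithmic time and normalized, has covariance $c(t)^{d/2}$. Its spectral density is proportional to $|\Gamma(d/4+\ii\omega)|^2$. We denote the exponent of this process by $\vartheta(d)$, for all real $d>0$.

\begin{corollary}\label{cor:heat}
The function $\vartheta$ is differentiable on $(0,\infty)$ with positive derivative, and
\[
\vartheta'(2)=\frac{6G-1}{8\pi^2}=0.0569\ldots,\qquad G=\sum_{k\ge0}\frac{(-1)^k}{(2k+1)^2}.
\]
\end{corollary}

For comparison, simulations give $\vartheta(1)\approx0.121$ and $\vartheta(3)\approx0.238$ \cite{MSBC}. A random polynomial of even degree $n$, whose $k$th coefficient is centered with variance $(k+1)^\alpha$, has no real zero with probability $n^{-2\vartheta(2\alpha+2)-2\vartheta(2)+o(1)}$ under the assumptions of \cite{DM,GM}. This exponent is therefore $\frac34+\frac{6G-1}{2\pi^2}\alpha+o(\alpha)$ as $\alpha\to0$.

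The dependence on the level is also determined to first order.

\begin{corollary}\label{cor:level}
For every $\ell\in\R$,
\[
0\le\theta^\ell(S_*)-\frac3{16}-\frac{\ell}{\pi^{3/2}}\le\frac{\ell^2}{4\pi}.
\]
\end{corollary}

\subsection{Strict monotonicity}

Let $\mathcal L$ be the set of finite even measures $\rho$ on $\R$ such that $\int\log^{1+\beta}(2+|\omega|)\,d\rho<\infty$ for some $\beta>0$. Let $X_\rho$ be the process with covariance $\int e^{\ii\omega t}d\rho$, and put $\rho'(0)=\lim_{x\downarrow0}\rho([-x,x])/(2x)$ when the limit exists. We write $\theta^\ell_\rho$ for the persistence exponent of $X_\rho$. For $\ell>0$, the ball exponent $\psi^\ell_\rho$ is the exponential rate of decay of $P(|X_\rho|<\ell\text{ on }[0,T])$.

\begin{theorem}\label{thm:strict}
Let $\rho,\tilde\rho\in\mathcal L$, and suppose that $\tilde\rho$ is not purely singular.
\begin{enumerate}
\item If $0<\rho'(0)<\infty$ and $\tilde\rho'(0)=0$, then $\theta^\ell_{\rho+\tilde\rho}>\theta^\ell_\rho$ for every $\ell\in\R$.
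\item $\psi^\ell_{\rho+\tilde\rho}>\psi^\ell_\rho$ for every $\ell>0$.
\end{enumerate}
\end{theorem}

The non-strict inequalities, with equality for singular $\tilde\rho$, are Theorem 3 of \cite{FFM}. Strictness is conjectured in Remark 4 there. The condition $\rho'(0)<\infty$ is needed, since otherwise $\theta^\ell_{\rho+\tilde\rho}=0$ by \cite[Theorem 1]{FFM}.

\section{Gaussian inequalities and continuity of exponents}

\subsection{Conditioning on a convex set}

Let $P^+$ be a centered Gaussian measure $P$ conditioned on a convex set of positive probability. A superscript $+$ on $E$, $\var$ or $\cov$ refers to $P^+$. Let $z=(z_1,\dots,z_n)$ be linear functionals which are independent standard Gaussians under $P$. By Pr\'ekopa's theorem, the law of $z$ under $P^+$ has a log-concave density with respect to the standard Gaussian measure. For such a law and a smooth function $F$,
\begin{align}
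\var^+F(z)&\le E^+|\nabla F(z)|^2, \label{eq:BL}\\
\var^+F(z)&\le\tfrac12E^+|\nabla F(z)|^2\qquad\text{if }E^+\nabla F(z)=0. \label{eq:B}
\end{align}
The first inequality is due to Brascamp and Lieb \cite{BL}, and the second is the key lemma of \cite{CFM}. Both extend from smooth positive densities to all log-concave ones by approximation. Applying \eqref{eq:BL} to exponential tilts of $P^+$ gives, for a linear functional $Z$,
\begin{equation}\label{eq:subg}
E^+e^{\lambda(Z-E^+Z)}\le e^{\lambda^2\var Z/2}\qquad(\lambda\in\R).
\end{equation}

The following lemma shows that conditioning loses a definite amount of variance.

\begin{lemma}\label{lem:deficit}
Let $Z$ and $Y$ be linear functionals with $\var Z,\var Y\le\sigma^2$ and $\cov(Z,Y)\ge b>0$. Suppose that $Y\ge\ell$ holds $P^+$-almost surely and that $E^+Y-\ell\le m$, where $m>0$. Then
\[
\var Z-\var^+Z\ge\frac{b^2}{4\sigma^2}\exp\Big(-\frac{8\sigma^2m^2}{b^2}\Big).
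\]
\end{lemma}

\begin{proof}
Put $a=8\sigma^2m/b^2$ and $F=e^{-a(Y-\ell)}$. Then $F\le1$ almost surely under $P^+$, and $E^+F\ge e^{-am}$ by Jensen's inequality. Apply Jensen's inequality to the probability measure $F\,dP^+/E^+F$, use \eqref{eq:subg}, and optimize in $\lambda$. This gives
\[
|\cov^+(Z,F)|\le\sigma\sqrt{2\log(1/E^+F)}\;E^+F\le\tfrac12ab\,E^+F.
\]
By \eqref{eq:BL}, the form $q(F_1,F_2)=E^+[\nabla F_1\cdot\nabla F_2]-\cov^+(F_1,F_2)$ is nonnegative definite. Since $E^+[\nabla Z\cdot\nabla F]\le-ab\,E^+F$, we have $|q(Z,F)|\ge\frac12ab\,E^+F$. Also $q(F,F)\le a^2\sigma^2E^+F$. The Cauchy--Schwarz inequality now gives $q(Z,Z)\ge b^2E^+F/(4\sigma^2)$, and $q(Z,Z)=\var Z-\var^+Z$.
\end{proof}

\subsection{Known properties of the exponents}

We use the following results of \cite[Theorems 1, 3 and 4]{FFM}. Let $\rho\in\mathcal L$ with $0<\rho'(0)<\infty$.
\begin{itemize}
\item[(F1)] The exponent $\theta^\ell_\rho$ exists and is finite.
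\item[(F2)] If $\tilde\rho\in\mathcal L$ and $\tilde\rho'(0)=0$, then $\theta^\ell_{\rho+\tilde\rho}\ge\theta^\ell_\rho$, with equality if $\tilde\rho$ is singular.
\item[(F3)] Consider a family of such measures for which the logarithmic moment is uniformly bounded for some fixed $\beta$, and $\rho([-x,x])/(2x)$ stays between two positive constants for $x$ in a fixed interval $(0,A)$. On this family $\theta^\ell_\rho$ is uniformly continuous for the distance $\|\rho_1-\rho_2\|_{\mathrm{TV}}+|\rho_1'(0)-\rho_2'(0)|$.
\end{itemize}
In particular, (F3) gives the following statement.
\begin{itemize}
\item[(F4)] If $S_n\to S$ locally uniformly in $\cS$ and all $S_n$ are bounded by one element of $\cS$, then $\theta^\ell(S_n)\to\theta^\ell(S)$.
\end{itemize}

\section{Periodic approximation}

Let $T$ be a positive integer, let $\omega_k=2\pi k/T$, and let $(z_k)_{k\in\Z}$ be independent standard Gaussians. On the circle $\R/T\Z$ we define
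\[
X^T_S(t)=\sqrt{\frac{S(0)}T}\,z_0+\sum_{k\ge1}\sqrt{\frac{2S(\omega_k)}T}\,(z_k\cos\omega_kt+z_{-k}\sin\omega_kt).
\]
Its covariance is $T^{-1}\sum_{k\in\Z}S(\omega_k)e^{\ii\omega_kt}$. We put
\[
\theta^\ell_T(S)=-\frac1T\log P(\min X^T_S>\ell).
\]

\begin{proposition}\label{prop:periodic}
For $S\in\cS$ and $\ell\in\R$ we have $\theta^\ell_T(S)\to\theta^\ell(S)$ as $T\to\infty$.
\end{proposition}

\subsection{Two lemmas}

Let $J$ be an interval with integer endpoints and length at most $T$. For a function $y$ on $J$ put $\|y\|_*^2=\sum_j\sup_{[j,j+1]}y^2$, where the sum runs over the unit intervals of $J$. The first lemma rests on a Cameron--Martin shift, as in \cite{AD}.

\begin{lemma}\label{lem:shift}
Let $X$ be $X_S$ or $X_S^T$, let $Y$ be any random continuous function on $J$, and let $0<\eta<1$. Then
\[
P\big(X+Y>\ell\text{ on }J,\ \|Y\|_*\le\eta\sqrt T\big)\le e^{\eps(\eta)T}\,P(X>\ell\text{ on }J)^{1-\sqrt\eta},
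\]
where $\eps(\eta)$ depends only on $S$ and $\eta$, and tends to $0$ with $\eta$.
\end{lemma}

\begin{proof}
Let $n_j$ be the integer part of $\eta^{-1/2}\sup_{[j,j+1]}|Y|$, and put $a_j=\sqrt\eta\,(n_j+1)$. If $\|Y\|_*\le\eta\sqrt T$, then $\sum n_j\le\sqrt\eta\,T$ and $\sum a_j^2\le4\eta T$. There are at most $\binom{T+\lfloor\sqrt\eta T\rfloor}{T}$ sequences with these properties.

Fix a Schwartz function $B\ge0$ such that $B\ge1$ on $[0,1]$ and $\hat B$ is supported in $[-1,1]$. For each of the sequences above put $h=\sum a_jB(\cdot-j)$, periodized in the case of the circle. On our event, $X+h>\ell$ on $J$ for one of these deterministic functions $h$. Since $S$ is bounded below on $[-1,1]$, Parseval's identity bounds the squared Cameron--Martin norm by $\|h\|^2\le C\sum a_j^2\le4C\eta T$. The Cameron--Martin formula and H\"older's inequality give
\[
P(X+h\in A)\le P(X\in A)^{1-1/p}e^{(p-1)\|h\|^2/2}\qquad(p>1).
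\]
Take $p=\eta^{-1/2}$ and sum over the sequences.
\end{proof}

\begin{lemma}\label{lem:small}
Let $0<\delta<1$. Let $Y$ be a centered stationary Gaussian process, on the line or on $\R/T\Z$, with spectral density at most $\gamma^2(1+|\omega|)^{-1-\delta}$. Then, with $C$ depending only on $\delta$,
\[
P\big(\|Y\|_*>C\gamma(\sqrt T+x)\big)\le e^{-x^2}\qquad(x>0).
\]
\end{lemma}

\begin{proof}
We have $\var Y(0)\le C\gamma^2$ and $\var(Y(s)-Y(t))\le C\gamma^2|s-t|^\delta$. Hence $E\sup_{[0,1]}Y^2\le C\gamma^2$ and $E\|Y\|_*\le C\gamma\sqrt T$. An element $h$ of the Cameron--Martin unit ball has norm at most $C\gamma$ in the Sobolev space $H^{(1+\delta)/2}$. Summing the Sobolev inequality over unit intervals gives $\|h\|_*\le C\gamma$. The claim follows from Gaussian concentration.
\end{proof}

\subsection{Proof of Proposition \ref{prop:periodic}}

Fix $0<\eta<1$ and $M>\theta^\ell(S)+1$. Choose $\delta\in(0,1)$ with $S(\omega)=o(|\omega|^{-1-\delta})$. For any $\gamma>0$ there is a real even $w\in C_c^\infty$, supported in some $[-R,R]$ with $R$ an integer, such that
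\[
|\sqrt{S(\omega)}-\hat w(\omega)|\le\gamma(1+|\omega|)^{-(1+\delta)/2}.
\]
Realize $X=X_S$ by applying the Fourier multiplier $\sqrt S$ to a white noise $W$, and write $X=w*W+Y$. For an integer $j$, regard the restriction of $W$ to $[j,j+T]$ as a white noise $W_j$ on the circle. The same multiplier produces a copy $X_j=w*W_j+Y_j$ of $X_S^T$. By Lemma \ref{lem:small} we can fix $\gamma$ so small that each of $\|Y\|_*$ and $\|Y_j\|_*$, taken on an interval of length at most $T$, exceeds $\eta\sqrt T/3$ with probability at most $e^{-MT}$.

On $[R,T-R]$ we have $X_0=X+Y_0-Y$. Lemma \ref{lem:shift} therefore gives
\[
P(\min X_0>\ell)\le2e^{-MT}+e^{\eps(\eta)T}P(X>\ell\text{ on }[R,T-R])^{1-\sqrt\eta}.
\]
Letting $T\to\infty$ and then $\eta\to0$, we get $\liminf\theta^\ell_T(S)\ge\theta^\ell(S)$.

For the converse, consider $\Delta_j=w*W-w*W_j$ on $[j,j+T]$. It vanishes on $[j+R,j+T-R]$, and it depends only on the noise within distance $2R$ of $j$ and $j+T$. Hence $P(\|\Delta_j\|_*>\eta\sqrt T/3)\le e^{-c_0T}$ for large $T$, where $c_0>0$ does not depend on $T$. Choose an integer $n\ge M/c_0$. For large $T$ the functions $\Delta_j$ with $j=0,5R,\dots,5(n-1)R$ are independent. Thus, outside an event of probability $(2n+1)e^{-MT}$, one of these $j$ satisfies $\|X-X_j\|_*\le\eta\sqrt T$ on $[j,j+T]$. By Lemma \ref{lem:shift},
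\[
P(X>\ell\text{ on }[0,T+5nR])\le(2n+1)e^{-MT}+ne^{\eps(\eta)T}P(\min X^T_S>\ell)^{1-\sqrt\eta}.
\]
The first term on the right is negligible compared with the left side, by the choice of $M$. Hence $\limsup\theta^\ell_T(S)\le\theta^\ell(S)$. \qed

\section{Proof of Theorems \ref{thm:convex} and \ref{thm:variation}}

\subsection{Convexity on the circle}

Let $P^+$ be the law of $(z_k)$ conditioned on the convex event $\{\min X_S^T>\ell\}$. A translation by $t$ rotates the pair $(z_k,z_{-k})$ through the angle $\omega_kt$ and preserves $P^+$. Consequently $E^+z_k=0$ for $k\ne0$, the $z_k$ are uncorrelated under $P^+$, and $E^+z_k^2=E^+z_{-k}^2$. By \eqref{eq:BL}, $E^+z_k^2\le1$ for $k\ne0$. So
\begin{equation}\label{eq:nuT}
\nu_T=\frac1{2T}\sum_{k\ne0}(1-E^+z_k^2)\,\delta_{\omega_k}
\end{equation}
is a nonnegative even measure, dominated by $\frac1{2T}\sum_k\delta_{\omega_k}$.

Jensen's inequality gives $e^{\lambda E^+z_0}\le e^{\lambda^2/2+T\theta_T^\ell(S)}$ for all $\lambda$. Hence
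\begin{equation}\label{eq:mean}
E^+X_S^T(t)=\sqrt{S(0)/T}\;E^+z_0\le\sqrt{2S(0)\,\theta^\ell_T(S)}.
\end{equation}

\begin{lemma}\label{lem:circle}
Let $g$ be continuous, even and compactly supported, with $g(0)=0$. Then $\Phi(\lambda)=\theta_T^\ell(Se^{\lambda g})$ satisfies
\[
\Phi'(0)=\int g\,d\nu_T,\qquad 0\le\Phi''(\lambda)\le\frac1{2T}\sum_kg(\omega_k)^2.
\]
\end{lemma}

\begin{proof}
Put $g_k=g(\omega_k)$. Replacing $S$ by $Se^{\lambda g}$ amounts to keeping the event fixed and giving the $k$th coordinate the variance $e^{\lambda g_k}$. Only finitely many coordinates are affected. Differentiating their Gaussian density, we find
\[
T\Phi'(\lambda)=\frac12\sum_kg_k(1-E^+z_k^2),\qquad
T\Phi''(\lambda)=\frac12\sum_kg_k^2\,E^+z_k^2-\frac14\var^+Q,
\]
where $Q=\sum g_kz_k^2$, and where $z_k$ and $P^+$ refer to the density $Se^{\lambda g}$. The formula for $\Phi'(0)$ and the upper bound for $\Phi''$ follow.

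Since $g_0=0$, the gradient $\nabla Q=(2g_kz_k)_k$ has mean zero under $P^+$. So \eqref{eq:B} applies and gives $\var^+Q\le2\sum g_k^2E^+z_k^2$. This is the inequality $\Phi''\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:convex}}

Let $\chi_R$ be continuous even cutoff functions with compact support and values in $[0,1]$, equal to $1$ on $[-R,R]$. Put $g=\log(S_1/S_0)$ and $g_R=g\chi_R$. By Lemma \ref{lem:circle} and Proposition \ref{prop:periodic}, $\theta^\ell(S_0e^{\lambda g_R})$ is convex in $\lambda$. For $0\le\lambda\le1$ these densities are bounded by $\max(S_0,S_1)\in\cS$. We let $R\to\infty$ and use (F4). \qed

\subsection{Proof of Theorem \ref{thm:variation}}

For $g$ as in Lemma \ref{lem:circle} and $\eps>0$, that lemma gives
\[
0\le\frac{\theta_T^\ell(Se^{\eps g})-\theta_T^\ell(S)}\eps-\int g\,d\nu_T\le\frac\eps{4T}\sum_kg(\omega_k)^2.
\]
Let $T\to\infty$ and then $\eps\to0$. We see that $\int g\,d\nu_T$ converges. Every vague limit point of $(\nu_T)$ is even and has density at most $1/(4\pi)$, so it is determined by these integrals. Hence $\nu_T$ converges vaguely to a measure $\nu$, and
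\begin{equation}\label{eq:compact}
0\le\theta^\ell(Se^g)-\theta^\ell(S)-\int g\,d\nu\le\frac1{8\pi}\int g^2\,d\omega.
\end{equation}

Now let $g$ be as in the theorem. Apply \eqref{eq:compact} to $g_+\chi_R$ and use (F4) and Fatou's lemma. This shows that $\int g_+\,d\nu<\infty$. Therefore $\int g_R\,d\nu\to\int g\,d\nu\in[-\infty,\infty)$, where $g_R=g\chi_R$, and \eqref{eq:compact} passes to the limit. This proves \eqref{eq:tangent}, the bound for $g\in L^2$, and the lower bound in \eqref{eq:derivative}.

For the upper bound write
\[
\eps g=(1-\eps)\frac{\eps g_R}{1-\eps}+\eps(g-g_R).
\]
Theorem \ref{thm:convex} and \eqref{eq:compact} give
\[
\limsup_{\eps\downarrow0}\frac{\theta^\ell(Se^{\eps g})-\theta^\ell(S)}\eps\le\int g_R\,d\nu+\theta^\ell(Se^{g-g_R})-\theta^\ell(S).
\]
By (F4) the right side tends to $\int g\,d\nu$ as $R\to\infty$. This proves \eqref{eq:derivative}, which also gives uniqueness. The last assertion of the theorem follows from the next lemma. \qed

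\begin{lemma}\label{lem:support}
Let $h\ge0$ be continuous, even, compactly supported and not identically zero, with $h(0)=0$. Suppose that
\[
0<b<\frac1{2\pi}\int h\sqrt S,\qquad \sigma^2>\frac1{2\pi}\int(S+h^2),\qquad m>|\ell|+\sqrt{2S(0)\theta^\ell(S)}.
\]
Then
\[
\int h^2\,d\nu_S^\ell\ge\frac{b^2}{8\sigma^2}\exp\Big(-\frac{8\sigma^2m^2}{b^2}\Big).
\]
\end{lemma}

\begin{proof}
Put $Z=\sqrt{2/T}\sum_{k\ge1}h(\omega_k)z_k$ and $Y=X_S^T(0)$. By convergence of Riemann sums and \eqref{eq:mean}, the hypotheses of Lemma \ref{lem:deficit} hold for large $T$. Since the $z_k$ are uncorrelated under $P^+$, we have $\var Z-\var^+Z=2\int h^2\,d\nu_T$. Now let $T\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:moments}}

We treat two cases together, since the second is needed in Section~7.
\begin{itemize}
\item[(I)] $J=[-T,T]$ and $X=X_*$.
\item[(II)] $J=\R/T\Z$ and $X=X^T_{S_*}$.
\end{itemize}
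In both cases $P^+$ denotes conditioning on $\{\min_JX>0\}$. We put $M_0=1$ and
\[
M_n(t_1,\dots,t_n)=E^+[X(t_1)\cdots X(t_n)].
\]

\subsection{Conditioning on a double zero}

In both cases the covariance of $X$ has the form
\[
C(t)=2\alpha\dn(\alpha t),
\]
where $\dn$ is the Jacobi function of some modulus $\kappa$. In case (I), $\kappa=1$ and $\alpha=1/2$. In case (II), $\kappa$ is determined by the ratio $K'/K=2\pi/T$ of the quarter periods, and $\alpha=2K/T$. This follows from the Fourier series
\[
\dn u=\frac\pi{2K}\sum_{k\in\Z}\frac{e^{\ii\pi ku/K}}{\cosh(\pi kK'/K)}.
\]
In case (II) we also have $C(t)=\sum_{n\in\Z}c(t+nT)$ by Poisson summation, and $(\kappa,\alpha)\to(1,1/2)$ as $T\to\infty$. Put
\[
V(t)=\kappa\sn^2(\alpha t),\qquad r(t)=\frac{1-\dn(\alpha t)}{V(t)}=\frac\kappa{1+\dn(\alpha t)}.
\]
Both functions take values in $[0,1]$. In case (I), $V=\mu^2$.

In case (I) the next lemma is a form of \cite[Lemma 4.2]{MS}. For related identities on an annulus see \cite{KS}.

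\begin{lemma}\label{lem:double}
For $u\in J$ and $y\in\R$,
\[
(X\mid X(u)=y,\ X'(u)=0)\inlaw y+V(\cdot-u)\big(X-y\,r(\cdot-u)\big).
\]
In case (I) we also have
\[
(X\mid X(T)=y)\inlaw y+\mu(T-\cdot)\big(X-y\tanh\tfrac{T-\cdot}4\big).
\]
\end{lemma}

\begin{proof}
Take $u=0$. The variables $X(0)$ and $X'(0)$ are independent, with variances $2\alpha$ and $2\alpha^3\kappa^2$. The conditional mean is $y\dn(\alpha t)=y-yV(t)r(t)$. With $a=\alpha s$ and $b=\alpha t$, the conditional covariance at $(s,t)$ is
\[
2\alpha\big[\dn(a-b)-\dn a\dn b-\kappa^2\sn a\cn a\sn b\cn b\big].
\]
By the addition theorem for $\dn$ this equals $2\alpha\kappa^2\sn^2a\,\sn^2b\,\dn(a-b)$, which is $V(s)V(t)C(s-t)$. The second identity follows from $c(s-t)-c(s)c(t)=\mu(s)\mu(t)c(s-t)$ and $1-c(t)=\mu(t)\tanh(t/4)$.
\end{proof}

\subsection{A closed equation for the moments}

For $\bm t=(t_2,\dots,t_n)$, let $\bm t^j$ denote $\bm t$ with $t_j$ removed.

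\begin{proposition}\label{prop:closed}
For $n\ge1$ and $s,t_2,\dots,t_n\in J$,
\begin{align}
M_n(s,\bm t)={}&\sum_{j=2}^nC(s-t_j)M_{n-2}(\bm t^j)\notag\\
&+\frac1{2\pi}\int_JC(s-u)\prod_{j=2}^nV(u-t_j)\,M_n(u,\bm t)\,du+D_n(s,\bm t).\label{eq:closed}
\end{align}
Here $D_n=0$ in case (II), while in case (I)
\[
D_n(s,\bm t)=\frac{M_{n-1}(\bm t)}{\sqrt{2\pi}}\sum_{e=\pm T}c(s-e)\prod_{j=2}^n|\mu(e-t_j)|.
\]
\end{proposition}

\begin{proof}
Let $m=\min_JX$. Since $\var(X(s)-X(t))>0$ for distinct points, the minimum is almost surely attained at a single point $\tau$ \cite[Lemma 2.6]{KP}. The law of $m$ has no atom: we can write $X=\xi C+\tilde X$ with a Gaussian variable $\xi$ independent of $\tilde X$, and $m$ is strictly increasing in $\xi$ because $C>0$.

Let $F=\prod_{j\ge2}X(t_j)$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\eps,\infty)$. The derivative of $m$ in a direction $h$ is $h(\tau)$. Gaussian integration by parts in the direction $C(s-\cdot)$ therefore gives
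\begin{equation}\label{eq:ibp}
E[X(s)F\chi(m)]=\sum_jC(s-t_j)\,E\Big[\chi(m)\prod_{i\ne j}X(t_i)\Big]+E[C(s-\tau)F\chi'(m)].
\end{equation}

We compute the contribution of interior points $\tau$ to the last term by the weighted Rice formula for the zeros of $X'$ \cite[Theorem 6.4]{AW}. That formula is an identity between two finite measures in the pair (point, path), so it extends from continuous to Borel weights. The contribution is
\[
\int_Jdu\,C(s-u)\int dy\,\chi'(y)\,p_0(y)\,E\big[X''(u)F\,1_{\{X\ge y\text{ on }J\}}\bigm|X(u)=y,\ X'(u)=0\big],
\]
where $p_0(y)$ is the density of $(X(u),X'(u))$ at $(y,0)$. Under the substitution of Lemma \ref{lem:double}, the event in the indicator becomes $\{X\ge y\,r(\cdot-u)\text{ on }J\}$, and $X''(u)$ becomes $2\kappa\alpha^2(X(u)-y\,r(0))$. Since $r$ is bounded and $P(m=0)=0$, the conditional expectation is continuous at $y=0$. Its value there is
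\[
2\kappa\alpha^2\prod_jV(u-t_j)\;E[X(u)F\,1_{\{m>0\}}].
\]
Moreover $2\kappa\alpha^2p_0(0)=1/(2\pi)$.

In case (I), the event $\{\tau=T\}$ contributes
\[
c(s-T)\int\chi'(y)\frac{e^{-y^2/2}}{\sqrt{2\pi}}\,E\big[F\,1_{\{X\ge y\text{ on }J\}}\bigm|X(T)=y\big]\,dy.
\]
By the second part of Lemma \ref{lem:double}, this conditional expectation tends to $\prod_j\mu(T-t_j)\,E[F\,1_{\{m>0\}}]$ as $y\to0$. The endpoint $-T$ is symmetric. We now let $\eps\to0$ in \eqref{eq:ibp} and divide by $P(m>0)$.
\end{proof}

\subsection{The equation on the line}

Let $p=c/(2\pi)$. This is a symmetric probability density with $\hat p(\omega)=\sech\pi\omega$. We shall pass from \eqref{eq:closed} to the equation
\begin{equation}\label{eq:line}
M_n(s,\bm t)=\sum_{j=2}^nc(s-t_j)M_{n-2}(\bm t^j)+\int_\R p(s-u)v(u)M_n(u,\bm t)\,du,
\end{equation}
where $v(u)=\prod_{j=2}^n\mu(u-t_j)^2$.

\begin{lemma}\label{lem:unique}
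For $n\ge2$ and given $\bm t$ and $M_{n-2}$, equation \eqref{eq:line} has at most one bounded continuous solution $M_n(\cdot,\bm t)$.
\end{lemma}

\begin{proof}
The difference $h$ of two solutions satisfies $h=p*(vh)$. Let $(\xi_k)$ be the random walk with step density $p$, started at $s$. By iteration, $|h(s)|\le\|h\|_\infty E\prod_{k=1}^Nv(\xi_k)$ for every $N$. The walk is recurrent, $v\le1$, and $v\le1/2$ on an interval. Hence the product tends to $0$ almost surely.
\end{proof}

Let $P_n(t_1,\dots,t_n)$ denote the right side of \eqref{eq:moments}, with $P_0=1$.

\begin{lemma}\label{lem:solution}
For $n\ge2$ and distinct $t_2,\dots,t_n$, the function $P_n(\cdot,\bm t)$ is bounded and continuous. It solves \eqref{eq:line} with $P_{n-2}$ in place of $M_{n-2}$.
\end{lemma}

\begin{proof}
Consider the meromorphic function $h(\zeta)=P_n(\zeta,\bm t)$ in the strip $|\Im\zeta|\le\pi$. Expansion along the first row gives
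\begin{equation}\label{eq:row}
\pf\mathbb L(\zeta,\bm t)=\sum_{j=2}^n(-1)^jL(t_j-\zeta)\pf\mathbb L(\bm t^j)+\text{const},
\end{equation}
where the constant occurs only for odd $n$. The Pfaffian vanishes at $\zeta=t_j$, which cancels the zero of $\mu(t_j-\zeta)$. Thus $h$ is holomorphic in the open strip, and it is bounded as $|\Re\zeta|\to\infty$.

We have
\[
\mu(x\pm\ii\pi)=\frac1{\mu(x)},\qquad L(x\pm\ii\pi)=L(x)\mp\frac{\ii\pi}{\sinh^2x}.
\]
With \eqref{eq:row} these give
\begin{equation}\label{eq:difference}
h(u+\ii\pi)+h(u-\ii\pi)=2v(u)h(u)\qquad(u\in\R,\ u\ne t_j).
\end{equation}
The only singularities on the boundary of the strip are simple poles at $t_j\pm\ii\pi$. At $\zeta=t_j\pm\ii\pi+\eps$ we have
\[
\frac{L(t_j-\zeta)}{\mu(t_j-\zeta)}\sim\mp\frac{\ii\pi}{2\eps},\qquad \frac1{\mu(t_i-\zeta)}\to\mu(t_i-t_j)\quad(i\ne j).
\]
The factors of $\prod_{2\le i<k\le n}\mu(t_k-t_i)$ which involve $t_j$ have product $(-1)^j\prod_{i\ne j}\mu(t_i-t_j)$. So the residue of $h$ at $t_j\pm\ii\pi$ is
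\[
\mp\frac{\ii\pi}2\cdot\frac4\pi\,P_{n-2}(\bm t^j)=\mp2\ii\,P_{n-2}(\bm t^j).
\]

Fix $s\in\R$ and put $k(\zeta)=1/(2\sinh\frac{\zeta-s}2)$. Its only pole in the strip is $s$, with residue $1$, and $k(u\pm\ii\pi)=\pm c(s-u)/(2\ii)$. Hence each of the two residues of $kh$ at $t_j\pm\ii\pi$ equals $-c(s-t_j)P_{n-2}(\bm t^j)$. We integrate $kh/(2\pi\ii)$ around the boundary of the strip in the principal value sense, so that the boundary poles count with weight $1/2$. The result is
\[
\frac1{4\pi}\int_\R c(s-u)\big(h(u+\ii\pi)+h(u-\ii\pi)\big)\,du=h(s)-\sum_{j=2}^nc(s-t_j)P_{n-2}(\bm t^j).
\]
By \eqref{eq:difference} this is \eqref{eq:line}.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{prop:limit}
In both cases, $M_n\to P_n$ locally uniformly as $T\to\infty$, where $P_n$ is extended by continuity to coinciding points.
\end{proposition}

\begin{proof}
We first show that $M_1$ is bounded on $J$, uniformly in $T$. In case (II) this follows from \eqref{eq:mean} and Proposition \ref{prop:periodic}. In case (I) put $e(s)=\int_{|u|>T}p(s-u)\,du>0$. There is an absolute constant $A$ with $D_1(s)\le Ae(s)$ on $J$. At a maximum point $s$ of $M_1$, equation \eqref{eq:closed} gives $M_1(s)\le(1-e(s))M_1(s)+Ae(s)$. Hence $M_1\le A$.

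By \eqref{eq:subg}, each $M_n$ is then bounded on $J^n$, uniformly in $T$. All terms of \eqref{eq:closed} are non-negative and $|C'|\le C/2$, so $|\partial_sM_n|\le M_n/2$. By symmetry and the Arzel\`a--Ascoli theorem, every sequence of $T$'s has a subsequence along which all $M_n$ converge locally uniformly. We keep the notation $M_n$ for the limits, which are bounded. In case (I) the term $D_n$ tends to $0$. In case (II) the integral in \eqref{eq:closed} unfolds to an integral over $\R$ with $c$ in place of $C$. By dominated convergence the limits satisfy \eqref{eq:line}.

Lemmas \ref{lem:unique} and \ref{lem:solution} give $M_2=P_2$. The function $M_1$ is a bounded continuous solution of $M_1=p*M_1$, so it is constant, by recurrence of the walk. Applying \eqref{eq:BL} to $a^{-1}\int_0^aX(t)\,dt$ and passing to the limit, we get
\[
0\le\frac1{a^2}\int_0^a\!\!\int_0^aP_2(s,t)\,ds\,dt-M_1^2\le\frac{2\pi}a.
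\]
Since $P_2(s,t)\to4/\pi$ as $|s-t|\to\infty$, we conclude that $M_1=2/\sqrt\pi=P_1$. For $n\ge3$, the two lemmas give $M_n=P_n$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
In case (I), the mean $M_1$ is bounded and Lipschitz on $J$, uniformly in $T$. By \eqref{eq:subg}, the centered values of $X$ under $P^+$ are uniformly sub-Gaussian, and the centered increments are sub-Gaussian with variance parameter $O(|s-t|^2)$. So the conditioned laws are tight, and every limit is determined by its product moments. By Proposition \ref{prop:limit} these moments are the $P_n$, which are invariant under translations.
\end{proof}

\section{Proofs of Theorem \ref{thm:explicit} and Corollaries \ref{cor:heat} and \ref{cor:level}}

\subsection{Proof of Theorem \ref{thm:explicit}}

We work in case (II) and write $\nu=\nu^0_{S_*}$. The $z_k$ are uncorrelated under $P^+$, and $\var^+z_0\le1$. So \eqref{eq:nuT} gives
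\[
M_2(t,0)=M_1^2+C(t)-2\int e^{\ii\omega t}S_*(\omega)\,\nu_T(d\omega)+O(1/T).
\]
Let $T\to\infty$, using Proposition \ref{prop:limit}, the vague convergence of $\nu_T$ and the domination stated after \eqref{eq:nuT}. We obtain
\[
2\int e^{\ii\omega t}S_*\,d\nu=\frac4\pi+c(t)-P_2(t,0).
\]
Put $\varphi=1-\mu L$, so that $\mu(t)^2P_2(t,0)=\frac4\pi(1-\varphi(t))$. By \eqref{eq:line} with $n=2$, the right side above equals $\frac4\pi(p*\varphi)(t)$. Since $\hat p=S_*/(2\pi)$, it follows that
\begin{equation}\label{eq:phi}
\nu(d\omega)=\frac{\hat\varphi(\omega)}{2\pi^3}\,d\omega,\qquad \int\cos(\omega t)\,\nu(d\omega)=\frac{\varphi(t)}{\pi^2}.
\end{equation}
Explicitly,
\[
\varphi(t)=\frac{1+t/\sinh t}{1+\cosh t}=\frac12c(t)^2+\frac t4\,(c^2)'(t)+\frac t{2\sinh t}.
\]
The Fourier transforms of $c^2$ and $t/\sinh t$ are $4\pi\omega/\sinh\pi\omega$ and $\frac{\pi^2}2\sech^2\frac{\pi\omega}2$. Hence
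\[
\hat\varphi(\omega)=\frac{\pi^2\omega^2\cosh\pi\omega}{\sinh^2\pi\omega}+\frac{\pi^2}4\sech^2\frac{\pi\omega}2,
\]
and $\nu=\nu_*$.

Next, \eqref{eq:scaling} and \eqref{eq:tangent} give
\[
(a-1)\,\theta(S_*)\ge\int\log\frac{\cosh\pi\omega}{\cosh(\pi\omega/a)}\,\nu_*(d\omega)\qquad(a>0),
\]
with equality at $a=1$. The two sides therefore have the same derivative at $a=1$, that is,
\begin{align*}
\theta(S_*)&=\int\pi\omega\tanh(\pi\omega)\,\nu_*(d\omega)\\
&=\frac12\int_\R\frac{\omega^3\,d\omega}{\sinh\pi\omega}+\frac14\int_\R\omega\Big(\tanh\pi\omega-\tanh\frac{\pi\omega}2\Big)d\omega
=\frac18+\frac1{16}.
\end{align*}
Finally, $\theta(S)=a\,\theta(S(a\,\cdot))$. So \eqref{eq:universal} is \eqref{eq:tangent} at $S_*$, applied to the density $2\pi S(a\,\cdot)/S(0)$. \qed

\subsection{Proof of Corollaries \ref{cor:heat} and \ref{cor:level}}

\begin{proof}[Proof of Corollary \ref{cor:heat}]
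We have $\vartheta(d)=\theta(e^{g_d})$, where
\[
g_d(\omega)=\log\frac{|\Gamma(d/4+\ii\omega)|^2}{\Gamma(d/4)^2}=-\sum_{k\ge0}\log\Big(1+\frac{\omega^2}{(k+d/4)^2}\Big).
\]
The derivative $\dot g_d=\partial_dg_d$ is positive for $\omega\ne0$, and it grows logarithmically in $\omega$. Termwise differentiation shows that $|\partial_d^2g_d|\le(3/d)\dot g_d$. Hence, for fixed $d$ and small $|\eps|$,
\[
(\eps-A\eps^2)\dot g_d\le g_{d+\eps}-g_d\le(\eps+A\eps^2)\dot g_d
\]
with $A$ independent of $\omega$ and $\eps$. By \eqref{eq:tangent}, $\theta(e^g)$ is nondecreasing in $g$ among functions with $g(0)=0$. Applying \eqref{eq:derivative} in the directions $\pm\dot g_d$, we get
\[
\vartheta'(d)=\int\dot g_d\,d\nu^0_{e^{g_d}}\in(0,\infty).
\]

For $d=2$ the measure is $\nu_*$, and the integral formula for the digamma function gives
\[
\dot g_2(\omega)=\frac14\int_0^\infty\frac{1-\cos\omega t}{\sinh(t/2)}\,dt.
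\]
By \eqref{eq:phi} and $1-\varphi=\mu L$,
\[
\vartheta'(2)=\frac1{4\pi^2}\int_0^\infty L(t)\sech\frac t2\,dt.
\]
We integrate by parts, using $L=(t\coth t)'$, and put $t=2x$. The integral becomes
\[
-1+\int_0^\infty x\,(2\sech x-\sech^3x)\,dx.
\]
Now $\int_0^\infty x\sech x\,dx=2G$ and $2\sech^3=\sech-\sech''$, so $\int_0^\infty x\sech^3x\,dx=G-\frac12$. The integral is therefore $3G-\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:level}]
In case (II), raising the level from $0$ to $\ell$ is the same as shifting $z_0$ by $\beta=\ell\sqrt{T/(2\pi)}$. Hence
\[
T\big(\theta_T^\ell(S_*)-\theta^0_T(S_*)\big)=\frac{\beta^2}2-\log E^+e^{-\beta z_0}.
\]
By \eqref{eq:subg} and Jensen's inequality, the right side lies between $\beta E^+z_0$ and $\beta E^+z_0+\beta^2/2$. Since $\beta E^+z_0/T=\ell M_1/(2\pi)\to\ell\pi^{-3/2}$, the claim follows from Proposition \ref{prop:periodic}.
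\end{proof}

\section{Proof of Theorem \ref{thm:strict}}

By (F2) in the first part, and by Anderson's inequality in the second, we may replace $\tilde\rho$ by a smaller measure. So we assume that $\tilde\rho=U\,d\omega/(2\pi)$ with $U=\eps1_A$. Here $A$ is a bounded symmetric set of positive Lebesgue measure, at positive distance from the origin.

\subsection{Persistence exponents}

We first reduce to the class $\cS$. Replace $\rho$ on $[-1/n,1/n]$ by the constant density $\rho'(0)$. By (F3) this changes $\theta^\ell_\rho$ and $\theta^\ell_{\rho+\tilde\rho}$ by $o(1)$ as $n\to\infty$. Next delete the remaining singular part, which by (F2) changes neither exponent. For each fixed $n$, approximate the resulting density in $L^1$ with the logarithmic weight by an element of $\cS$ that agrees with it near $0$. Approximate $U$ in $L^1$ by a continuous function, and apply (F3) again.

In this way we obtain $S_n\in\cS$ and continuous even functions $U_n\ge0$ with the following properties. The values $S_n(0)$ are constant and the integrals $\int S_n$ are bounded. The $U_n$ are supported in a fixed compact subset of $\R\setminus\{0\}$ and converge to $U$ in $L^1$. Finally,
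\[
\theta^\ell(S_n)\to\theta_\rho^\ell,\qquad\theta^\ell(S_n+U_n)\to\theta^\ell_{\rho+\tilde\rho}.
\]

Put $\tilde S_n=S_n+U_n/2$ and $h_n=\sqrt{U_n/(2\tilde S_n)}\le1$. Then $S_n+U_n=\tilde S_n(1+h_n^2)$, and \eqref{eq:tangent} gives
\[
\theta^\ell(S_n+U_n)\ge\theta^\ell(\tilde S_n)+\frac12\int h_n^2\,d\nu^\ell_{\tilde S_n}\ge\theta^\ell(S_n)+\frac12\int h_n^2\,d\nu^\ell_{\tilde S_n}.
\]
We have $\int h_n\tilde S_n^{1/2}=\int\sqrt{U_n/2}\to\int\sqrt{U/2}>0$. The quantities $\int h_n^2$, $\int\tilde S_n$ and $\theta^\ell(\tilde S_n)$ are bounded. So Lemma \ref{lem:support} applies for large $n$ with constants $b,\sigma,m$ independent of $n$. Letting $n\to\infty$ proves the first assertion.

\subsection{Ball exponents}

Let $X_s=X_\rho+\sqrt s\,Y$, where $Y$ is an independent process with spectral density $U$. Put
\[
\Lambda(s)=-\log P(|X_s|<\ell\text{ on }[0,T]),
\]
and let $P^+$ denote conditioning on this symmetric convex event. By Anderson's inequality $\Lambda$ is nondecreasing. Write $Y=\sum_i\sqrt{\lambda_i}\,e_iz_i$ for the Karhunen--Lo\`eve expansion on $[0,T]$. Then $\lambda_i\le\sup U=\eps$.

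If we raise the parameter $s$ only in the first $n$ terms, $\Lambda$ changes at the rate $\frac1{2s}\sum_{i\le n}(1-E^+z_i^2)$. Raising it in the other terms can only increase $\Lambda$, again by Anderson's inequality. Each summand is non-negative by \eqref{eq:BL} and symmetry. Thus, wherever $\Lambda$ is differentiable,
\[
\Lambda'(s)\ge\frac1{2s\eps}\sum_i\lambda_i(1-E^+z_i^2)=\frac1{2s\eps}\int_0^T\big(\var Y(t)-\var^+Y(t)\big)\,dt.
\]
Apply Lemma \ref{lem:deficit} to the functionals $Y(t)$ and $X_s(t)$. Their covariance is $\sqrt s\,\var Y(0)$, and under $P^+$ we have $X_s(t)\ge-\ell$ and $E^+X_s(t)=0$. So the integrand is bounded below by a positive constant, uniformly in $T$, in $t\in[0,T]$ and in $s\in[1/2,1]$. Hence $\Lambda(1)-\Lambda(0)\ge c_1T$ with $c_1>0$ independent of $T$. Dividing by $T$ proves the second assertion. \qed

\end{document}
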